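# The stable marriage of Poisson and Lebesgue: percolation below the critical appetite and the planar tail exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $d\ge2$ the claimed set of the stable allocation to a Poisson process percolates for some appetite strictly below 1. This solves the problem left open by Freire, Popov and Vachkovskaia. At the critical appetite we show that the allocation distance has tail $O(t^{-d/2})$, and we prove the same for the two-color stable matching. This determines the critical exponent in the plane, answering the planar case of a question of Holroyd, Pemantle, Peres and Schramm. Away from criticality we find the exact exponential decay rate, which also proves a conjecture of Hoffman, Holroyd and Peres. All three results rest on one concentration inequality.

## 1. Introduction

We write $|A|$ for volume, $B(x,t)$ for the open ball, and $B_t=B(0,t)$.

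Let $\omega$ be a Poisson process of intensity 1 in $\mathbb R^d$. Its points are called *centers*, and points of $\mathbb R^d$ are called *sites*. An allocation with *appetite* $\alpha\in(0,\infty)$ gives the centers disjoint territories of volume at most $\alpha$. It is *stable* if, disregarding a null set of sites, there is no site $x$ and center $\xi$ such that both of the following hold:

- $x$ is unclaimed, or is closer to $\xi$ than to its own center;
- the territory of $\xi$ has volume less than $\alpha$, or contains a site farther from $\xi$ than $x$.

Hoffman, Holroyd and Peres [HHP1, Theorems 1, 3, 4] proved that a stable allocation exists and is almost surely unique up to null sets. They also proved that almost every site is claimed if and only if $\alpha\ge1$. We study four objects:

- $\mathcal C$, the closure of the set of claimed sites;
- $X$, the distance from the origin to its center, with $X=\infty$ if the origin is unclaimed;
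- $R$, the essential radius of the territory of a center added at the origin;
- $Y$, the distance from a typical point to its partner in the stable matching between two independent Poisson processes of intensity 1, called red and blue. Here stable means that no red and blue points are closer to each other than to their partners [HPPS].

### Previous results

To my knowledge, the following are the best known results.

**Percolation.** Let $\alpha_p(d)$ be the supremum of the appetites for which the origin almost surely lies in no unbounded connected subset of $\mathcal C$. Trivially $\alpha_p(d)\le1$. Addressing a question from [HHP1], Freire, Popov and Vachkovskaia [FPV] proved that $\alpha_p(d)>0$; see also [G]. By comparison with the Boolean model they showed that $\limsup_d2^d\alpha_p(d)\le1$. They left open whether $\alpha_p(d)<1$ in the plane and in other low dimensions. The plane is the essential case: simulations put the planar Boolean threshold above 1, so that comparison is not expected to help. An analogous question for the divisible sandpile was recently answered in [BP].

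**Critical tails.** Let $\alpha=1$. By [HHP1, Theorem 7] and [HPPS, Theorems 2, 6],
$$\mathbb EX^{d/2}=\mathbb EY^{d/2}=\infty\quad(d\le2),\qquad \mathbb EX^d=\mathbb EY^d=\infty\quad(d\ge3).\tag{1}$$
Holroyd, Pemantle, Peres and Schramm [HPPS] bounded both tails by $Ct^{-s(d)}$, where $s(1)=1/2$, $s(2)=0.496\ldots$, $s(3)=0.449\ldots$, and $s(d)<1$ for all $d$. They call the correct power law for $d\ge2$ "a fascinating unsolved question". For $d=1$, [HHP2] gives $\mathbb ER^{1/18}<\infty$.

**Off-critical tails.** By [HHP2], $X^d$ has an exponential moment if $\alpha>1$, and $R^d$ has one if $\alpha<1$. Explicit bounds on the rates were obtained only for $d=1$ or $\alpha\notin[2^{-d},2^d]$. That paper conjectures that $R^d$ also has an exponential moment for $\alpha>1$.

### New results

**Theorem 1.** *For every $d\ge2$ there is $\alpha_0<1$ such that, for all $\alpha\ge\alpha_0$, the set $\mathcal C$ almost surely has an unbounded component. In particular $\alpha_p(d)<1$. If $d=2$ and $\alpha\ge\alpha_0$, then almost surely all components of $\mathbb R^2\setminus\mathcal C$ are bounded.*

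**Theorem 2.** *Let $d\ge1$ and $\alpha=1$. For all $t>0$,*
$$\mathbb P(X\ge t)\le\frac1{2\sqrt{|B_{t/2}|}},\qquad \mathbb P(Y\ge t)\le\frac1{\sqrt{2|B_{t/2}|}},\qquad \mathbb P(R>t)\le C_d\,t^{-d/6}.$$
*Together with (1), this shows that in the plane the $p$-th moments of $X$ and $Y$ ($p>0$) are finite if and only if $p<1$.*

**Theorem 3.** *Let $d\ge1$, $\alpha\ne1$ and $q=(\alpha-1-\log\alpha)/\alpha$. Then $\mathbb P(t\le X<\infty)\le e^{-q|B_t|}$ for all $t>0$, and*
$$\lim_{t\to\infty}\frac{\log\mathbb P(t\le X<\infty)}{|B_t|}=\lim_{t\to\infty}\frac{\log\mathbb P(R>t)}{|B_t|}=-q .$$

For $d\ge3$, Theorem 2 raises the known exponent from below 1 to $d/2$, the value suggested by central limit fluctuations. In particular $X$ and $Y$ have finite mean. I do not prove a matching lower bound in these dimensions. The exponent $d/6$ for $R$ is not claimed to be sharp, and $\alpha_0$ is not explicit.

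### Method

Regard each center as a pile of mass $\alpha$ that spreads over its territory, and stop the spreading at distance $t$. Adding a center may change the resulting measure far away, but the change is nonnegative and has total mass $\alpha$. We deduce that the mass in *any* bounded set is at least as concentrated as it was initially (Proposition 6). No bound on the range of dependence is needed.

This quickly gives the upper bounds in Theorems 2 and 3. Theorem 1 needs two more steps: a geometric lemma showing that the unclaimed set needs a definite volume to disconnect anything, and a Peierls argument at a coarse scale.

Throughout, $A$ denotes a bounded Borel set, and $\mathbb E_\lambda$ refers to a Poisson process of intensity $\lambda$.

## 2. The allocation as a redistribution of mass

We use the center-optimal Gale–Shapley construction of [HHP1], written in terms of radii. The monotonicity below also goes back to [HHP1].

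For a locally finite set $\omega$ and $r\in[0,\infty]^\omega$, put
$$V_\xi(r)=\{x:|x-\zeta|\ge\min(r_\zeta,|x-\xi|)\text{ for all }\zeta\in\omega\},$$
$$(\Phi r)_\xi=\inf\{s:|V_\xi(r)\cap B(\xi,s)|\ge\alpha\}.$$
Thus $V_\xi(r)$ consists of the sites not covered by the ball $B(\zeta,r_\zeta)$ of a center closer than $\xi$.

The map $\Phi$ is increasing. So $\Phi^k0$ increases to a limit $r=r(\omega)$, and $\Phi r\ge r$. Also $V_\xi(\Phi^k0)\downarrow V_\xi(r)$. If $r_\xi<\infty$, then $|V_\xi(\Phi^k0)\cap B(\xi,r_\xi)|\ge\alpha$ for every $k$, and in the limit $(\Phi r)_\xi\le r_\xi$. Hence $\Phi r=r$.

Write $V_\xi=V_\xi(r)$ and $T_\xi=V_\xi\cap B(\xi,r_\xi)$. Outside a null set, $x\in T_\xi$ exactly when $\xi$ is the nearest center whose ball contains $x$. We have $|T_\xi|\le\alpha$, with equality if $r_\xi<\infty$.

These territories form a stable allocation. Indeed, the second condition for an unstable pair $(x,\xi)$ implies $x\in B(\xi,r_\xi)$, which rules out the first condition. For Poisson $\omega$ this is therefore the allocation of Section 1.

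By induction on $k$, adding centers increases the radii of the existing centers and shrinks their sets $V_\xi$. If $\omega_n\uparrow\omega$, then $\bar r=\lim r(\omega_n)$ is at most $r(\omega)$. The limiting argument above gives $\Phi\bar r\le\bar r$, so $\Phi^k0\le\bar r$ for all $k$. Therefore
$$r_\xi(\omega_n)\uparrow r_\xi(\omega),\qquad V_\xi(\omega_n)\downarrow V_\xi(\omega).\tag{2}$$

For $0<t<\infty$, define the sites still unclaimed and the appetite still unused at distance $t$:
$$U_t=\mathbb R^d\setminus\bigcup_\xi B(\xi,r_\xi\wedge t),\qquad m_\xi(t)=\alpha-|T_\xi\cap B(\xi,t)|=\big(\alpha-|V_\xi\cap B(\xi,t)|\big)_+ .$$
Then $X\ge t$ if and only if $0\in U_t$, and $m_\xi(t)>0$ if and only if $r_\xi>t$. Define the measures
$$\sigma_t^+=\sum_\xi m_\xi(t)\delta_\xi,\qquad \sigma_t^-=\mathrm{Leb}|_{U_t},\qquad \nu_t=\mathrm{Leb}+\sigma_t^+-\sigma_t^- .$$

**Lemma 4.**

(a) *$\nu_t$ is a sum, over the centers $\xi$, of measures of mass $\alpha$ carried by $B(\xi,t)$. Moreover $\mathbb E_\lambda\nu_t(A)=\lambda\alpha|A|$.*

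(b) *Adding centers increases $\sigma_t^+$ and shrinks $U_t$. Also $\nu_t(A;\omega\cap B_n)\uparrow\nu_t(A;\omega)$ as $n\to\infty$.*

(c) *$0\le\nu_t(A;\omega\cup\{x\})-\nu_t(A;\omega)\le\alpha$ for all $\omega$ and $x$.*

(d) *If $x\in U_t$, then $\sigma_t^+(B(x,t))=0$.*

*Proof.* (a) The center $\xi$ contributes $\mathrm{Leb}|_{T_\xi\cap B(\xi,t)}+m_\xi(t)\delta_\xi$. By stationarity, $\mathbb E_\lambda\nu_t$ is a multiple of Lebesgue measure. The multiple is $\lambda\alpha$, because
$$\alpha\,\#(\omega\cap B_{n-t})\le\nu_t(B_n)\le\alpha\,\#(\omega\cap B_{n+t})\qquad(n>t).$$

(b) This follows from the monotonicity of $r_\xi$ and $V_\xi$, and from (2).

(c) For finite $\omega$, the difference of the two measures is nonnegative by (b), and has total mass at most $\alpha$ by (a). The general case follows from the limit in (b).

(d) If $m_\xi(t)>0$, then $r_\xi>t$, so $B(\xi,t)$ is disjoint from $U_t$. ∎

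## 3. Concentration

The next lemma bounds the fluctuations of a monotone functional through its mean at a different intensity. A closely related inequality for Bernoulli variables is due to Alon et al. [A+].

**Lemma 5.** *Let $F$ be a measurable real function on the finite subsets of a ball $D$, with $0\le F(\omega\cup\{x\})-F(\omega)\le1$ for all $\omega$ and $x$. For real $\theta\ne0$, put $g(\theta)=(e^\theta-1)/\theta$. Then*
$$\log\mathbb E_\lambda e^{\theta F}\le\theta\,\mathbb E_{\lambda g(\theta)}F .$$

*Proof.* Take $n$ independent slots. Each contains a uniform point of $D$ with probability $p=\lambda|D|/n$, and is otherwise empty. Put $p'=p\,g(\theta)$, and take $n$ so large that $p,p'\le1$.

Fix all slots but one. Let $F_0$ be the value of $F$ when that slot is empty, and $F_0+u(z)$ its value when the slot contains $z$. Let $\bar u$ be the average of $u$ over $D$. Since $0\le u\le1$, convexity gives $e^{\theta u}-1\le(e^\theta-1)u$. So the average of $e^{\theta F}$ over this slot is at most
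$$e^{\theta F_0}\big(1+p(e^\theta-1)\bar u\big)\le e^{\theta(F_0+p'\bar u)}.$$
Here $F_0+p'\bar u$ is the average of $F$ over the slot when it is occupied with probability $p'$. As a function of the other slots, it again increases by an amount in $[0,1]$ when a slot is filled.

Treating the slots in turn gives $\mathbb E^{(p)}e^{\theta F}\le\exp(\theta\,\mathbb E^{(p')}F)$, where the superscript is the occupation probability. Now let $n\to\infty$, so that the binomial numbers of points converge to Poisson variables. On the left use Fatou's lemma. On the right use uniform integrability, which holds because $|F-F(\emptyset)|$ is at most the number of points. ∎

**Proposition 6.** *At intensity 1, for every $\alpha$, $t$, $A$ and real $\theta$,*
$$\log\mathbb Ee^{\theta\nu_t(A)}\le|A|(e^{\theta\alpha}-1).\tag{3}$$
*In particular $\operatorname{Var}\nu_t(A)\le\alpha^2|A|$.*

*Proof.* By Lemma 4(c), Lemma 5 applies to $F=\nu_t(A;\omega\cap B_n)/\alpha$, with $\theta\alpha$ in place of $\theta$. We have $0\le\alpha F\le|A|+\alpha\,\#(\omega\cap A)$, so we may let $n\to\infty$ by Lemma 4(b) and dominated convergence. Lemma 4(a) then gives
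$$\log\mathbb Ee^{\theta\nu_t(A)}\le\theta\,\mathbb E_{g(\theta\alpha)}\nu_t(A)=\theta\alpha\,g(\theta\alpha)|A|,$$
which is (3). The two sides of (3) agree to first order at $\theta=0$. Comparing second derivatives bounds the variance. ∎

Put $O=\bigcup_\xi B(\xi,r_\xi)$ and $U=\mathbb R^d\setminus O$. Almost every site of the open set $O$ is claimed, so $O\subset\mathcal C$.

**Corollary 7.** *Suppose that $\alpha\le1$, $|A|\le W$, $w>0$ and $w\ge2(1-\alpha)W$. Then*
$$\mathbb P(|U\cap A|\ge w)\le\exp\big(-w^2/(8W)\big).$$

*Proof.* Take $t>\operatorname{diam}A$, and note that $U\subset U_t$. If $|U\cap A|\ge w$, then $\sigma_t^+(A)=0$ by Lemma 4(d). Hence $\nu_t(A)\le|A|-w\le\alpha|A|-w/2$. For $\theta>0$, (3) gives $\mathbb Ee^{-\theta(\nu_t(A)-\alpha|A|)}\le e^{\theta^2W/2}$. Apply Markov's inequality with $\theta=w/(2W)$. ∎

## 4. Proof of Theorem 2

**The allocation distance.** Let $A=B_{t/2}$. By Lemma 4(d), at most one of $\sigma_t^+(A)$ and $\sigma_t^-(A)$ is nonzero. Since $\alpha=1$, Lemma 4(a) shows that both have mean $|A|\,\mathbb P(X\ge t)$. Therefore, by Proposition 6,
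$$2|A|\,\mathbb P(X\ge t)=\mathbb E\big|\nu_t(A)-|A|\big|\le\sqrt{|A|}.$$

**The matching distance.** First allow arbitrary red and blue intensities $\lambda,\lambda'$. Call a red–blue pair an *edge*. Almost surely all edge lengths are distinct, and stability is then equivalent to this rule: an edge is used if and only if no shorter edge sharing an endpoint with it is used.

Let $A=B_{t/2}$. Call a point *free* if it has no partner at distance less than $t$. Let $F$ be the number of free red points in $A$ minus the number of free blue points in $A$.

To compute $F$ by the rule, we need only the points that can be reached from $A$ by self-avoiding paths whose step lengths are decreasing and less than $t$. Put $\Lambda=\lambda+\lambda'$. The expected number of such paths with $k$ steps is at most $\Lambda|A|(\Lambda|B_t|)^k/k!$, which is summable. (This is the descending chain argument of [HM].) So the rule defines a unique matching, and $F$ is unchanged by restricting to $B_n$ once $n$ is large.

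The non-free red and blue points are paired by edges shorter than $t$, so they have equal intensities. Thus $\mathbb E_{\lambda,\lambda'}F=(\lambda-\lambda')|A|$.

For a finite configuration, apply the rule by examining the edges in order of length, breaking ties in a fixed way. Run this procedure with and without one additional red point. We claim that at every stage the unmatched sets differ by exactly one point, which is either an extra red point in the first run or an extra blue point in the second.

Indeed, an edge accepted in only one run must contain this point. The other endpoint of the edge then becomes the extra point, in the other run. This proves the claim. So adding a red point increases $F$ by 0 or 1. Symmetrically, adding a blue point decreases $F$ by 0 or 1.

Restrict to $B_n$. Apply Lemma 5 to the red points, given the blue points. Then apply it to the blue points, changing the signs of both the functional and $\theta$. Since $|F|$ is at most the number of points in $A$, we may let $n\to\infty$. This gives
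$$\log\mathbb E_{1,1}e^{\theta F}\le\theta\,\mathbb E_{g(\theta),g(-\theta)}F=(e^\theta+e^{-\theta}-2)|A|.$$
Hence $\mathbb E_{1,1}F^2\le2|A|$. By stability, $A$ cannot contain free points of both colors. So
$$2|A|\,\mathbb P(Y\ge t)=\mathbb E_{1,1}|F|\le\sqrt{2|A|}.$$

**The territory radius.** We may assume that $t$ is large. Put $\omega^0=\omega\cup\{0\}$ and $\varepsilon=t^{-1/6}$. By the Mecke formula, $\mathbb E\,m_0(t;\omega^0)$ is the intensity of $\sigma_t^+$, which equals $\mathbb P(X\ge t)$.

Let $E$ be the event that $r_0(\omega^0)>t$ and $\omega\cap B_{5\varepsilon}=\emptyset$. Suppose that $E$ occurs and $\varepsilon<|x|<2\varepsilon$. The ball $B(x,\varepsilon/2)$ lies in $V_0(\omega^0)\cap B_t$. Adding a center at $x$ removes this ball from $V_0$, because $|B_{r_x}|\ge1$ and the sites of the ball are closer to $x$ than to $0$. Hence $m_0(t;\omega^0\cup\{x\})\ge|B_{\varepsilon/2}|$.

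Considering only configurations with exactly one point in $B_{5\varepsilon}$, we get
$$\mathbb P(X\ge t)\ge\int_{\varepsilon<|x|<2\varepsilon}\mathbb E\big[\mathbf 1_E\,m_0(t;\omega^0\cup\{x\})\big]\,dx\ge c\,\varepsilon^{2d}\,\mathbb P(E).$$
Since $R\le r_0(\omega^0)$, it follows that $\mathbb P(R>t)\le C\varepsilon^d+C\varepsilon^{-2d}t^{-d/2}=2Ct^{-d/6}$. ∎

## 5. Proof of Theorem 3

With $\theta=-\alpha^{-1}\log\alpha$, inequality (3) reads
$$\mathbb Ee^{\theta(\nu_t(A)-|A|)}\le e^{-q|A|}.\tag{4}$$

**Upper bounds for $\alpha>1$.** Here $\theta<0$, so
$$\mathbb P(\sigma_t^+(A)=0)\le\mathbb P(\nu_t(A)\le|A|)\le e^{-q|A|}.$$
By Lemma 4(d), $X\ge t$ implies $\sigma_t^+(B_t)=0$. Thus $\mathbb P(X\ge t)\le e^{-q|B_t|}$.

If $R>t$, then $V_0(\omega^0)$ contains some $x$ with $|x|>t$. This means that $x\in U_{|x|}(\omega^0)\subset U_{|x|}(\omega)$. Choose $z\in\mathbb Z^d$ within distance $\sqrt d$ of $x$, and put $s=|z|-\sqrt d$. Then $x\in U_s(\omega)$, so $\sigma_s^+$ vanishes on $B(z,|z|-2\sqrt d)$. Hence, for large $t$,
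$$\mathbb P(R>t)\le\sum_{|z|\ge t-\sqrt d}\exp\big(-q|B_{|z|-2\sqrt d}|\big)=e^{-(q+o(1))|B_t|}.$$

**Upper bounds for $\alpha<1$.** Here $\theta>0$. If $r_0(\omega^0)>t$, then $\nu_t(B_t;\omega^0)\ge|B_t|$. So $\nu_t(B_t;\omega)\ge|B_t|-\alpha$ by Lemma 4(c). By (4),
$$\mathbb P(R>t)\le\mathbb P(r_0(\omega^0)>t)\le\alpha^{-1}e^{-q|B_t|}.$$
The intensity $\rho_t=\mathbb E\,m_0(t;\omega^0)$ of $\sigma_t^+$ is therefore at most $e^{-q|B_t|}$. Lemma 4(a) gives $\mathbb P(X\ge t)=1-\alpha+\rho_t$. Since $\rho_t\to0$, we get $\mathbb P(t\le X<\infty)=\rho_t$.

**Lower bounds.** Let $(\sigma,\bar\sigma)=(\sigma^-,\sigma^+)$ if $\alpha>1$, and $(\sigma,\bar\sigma)=(\sigma^+,\sigma^-)$ if $\alpha<1$. In both cases
$$\mathbb E\sigma_t(A)=|A|\,\mathbb P(t\le X<\infty).$$

Fix $\eta>0$, and fix $\lambda>0$ such that $\lambda\alpha-1$ and $\alpha-1$ have opposite signs. Under a Poisson process of intensity $\lambda$, the measure $\sigma_s$ has intensity at least $|\lambda\alpha-1|$, by Lemma 4(a). The measure $\bar\sigma_s$ has an intensity $\kappa_s$ that tends to 0 as $s\to\infty$, by scaling and the upper bounds.

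Put $A=B_{\eta t}$ and $D=B_{(1+\eta)t}$. Let $\mathbb Q$ be the Poisson law with intensity $\lambda$ in $D$ and 1 outside. Couple $\omega\sim\mathbb Q$ with a homogeneous process $\omega'$ of intensity $\lambda$, so that they agree in $D$ and one contains the other. By Lemma 4(b), for every Borel set $A'\subset D$,
$$|\sigma_s^\pm(A';\omega)-\sigma_s^\pm(A';\omega')|\le|\nu_s(D;\omega)-\nu_s(D;\omega')|.$$
By Lemma 4(a), the right side is at most $\alpha$ times the number of points of $\omega\cup\omega'$ within distance $s$ of $\partial D$. For fixed $s$, its mean is $O(t^{d-1})$.

Between distances $s$ and $t$, each decrease of $\sigma(A)$ uses up an equal amount of $\bar\sigma_s$ located within distance $t$ of $A$. Thus $\sigma_t(A)\ge\sigma_s(A)-\bar\sigma_s(D)$, and
$$\mathbb E_{\mathbb Q}\sigma_t(A)\ge|\lambda\alpha-1|\,|A|-\kappa_s|D|-O(t^{d-1}).$$
For a suitable fixed $s$, this is at least $ct^d$ for all large $t$. The second moment of $\sigma_t(A)$ is $O(t^{2d})$. So the Paley–Zygmund inequality gives $\mathbb Q(\sigma_t(A)\ge1)\ge c'>0$.

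Let $h(\lambda)=\lambda\log\lambda-\lambda+1$. In $\mathbb Q$-probability,
$$\log\frac{d\mathbb Q}{d\mathbb P}=\#(\omega\cap D)\log\lambda-(\lambda-1)|D|=(h(\lambda)+o(1))|D|.$$
Consequently
$$|A|\,\mathbb P(t\le X<\infty)\ge\mathbb P(\sigma_t(A)\ge1)\ge e^{-(h(\lambda)+o(1))|D|}.$$
Let $t\to\infty$, and then let $\eta\to0$ and $\lambda\to1/\alpha$. Since $h(1/\alpha)=q$, this gives the lower bound for $X$.

The lower bound for $R$ follows. By the Mecke formula and stationarity,
$$\mathbb P(t<X<\infty)=\mathbb E\,|T_0(\omega^0)\setminus B_t|\le\alpha\,\mathbb P(R>t).\qquad∎$$

## 6. Disconnection requires volume

From now on $d\ge2$ and $\frac12\le\alpha\le1$. (For $\alpha\ge1$ we have $\mathcal C=\mathbb R^d$.) Define $a$ by $|B_a|=\frac12$. Then $r_\xi\ge a$ for every center.

Corollary 7 controls only the volume of $U$, and a set of tiny volume could still disconnect its complement. We now show that this does not happen in typical regions, whatever the radii are.

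Let $L$ be large. Call $z\in\mathbb Z^d$ *regular* if both of the following hold:

- $B(Lz,4L)$ contains at most $2|B_{4L}|$ centers;
- every closed segment of length $L^{1/3}$ in $B(Lz,3L)$ comes within distance $a/2$ of a center.

Regularity depends only on $\omega\cap B(Lz,4L)$, and its probability tends to 1 as $L\to\infty$. To see this for the second condition, round the endpoints of the segment to a grid, moving them by at most $a/4$. There are $O(L^{2d})$ rounded segments, and the $a/4$-neighborhood of each is empty with probability at most $e^{-cL^{1/3}}$.

**Lemma 8.** *For every sufficiently large $L$ there is $\delta=\delta(d,L)>0$ with the following property. Let $z$ be regular, let the radii $r_\xi\ge a$ be arbitrary, and put $O=\bigcup_\xi B(\xi,r_\xi)$. If $|B(Lz,3L)\setminus O|<\delta$, then some component $O_z$ of $O\cap B(Lz,3L)$ satisfies*
$$|B(Lz,L)\setminus O_z|<2v,\qquad\text{where } v=|B_{L/8}|.$$

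*Proof.* Take $z=0$ and $D=B_{3L}$. Assume that $L>\max(1,a)$ and $4L^{-1/3}<a/2$. Suppose that there is a sequence of counterexamples with $|D\setminus O|<v$ and $|D\setminus O|\to0$.

In each counterexample, the components of $O\cap D$ can be split into two classes, each with volume at least $v$ in $B_L$. If some component has volume at least $v$ in $B_L$, let it form one class. Otherwise collect components until their volume in $B_L$ lies in $[v,2v)$.

Every ball that meets $D$ does so in a convex set, and so belongs to one class. It does not contain $D$, so its boundary meets $D$.

**Step 1: a limiting configuration.** By a *disc* we mean a closed ball of radius at least $a$, or a closed half-space, which has radius $\infty$. A disc is *small* if its radius is less than $L$, and *large* otherwise.

Consider the discs whose boundary meets $\overline D$, with locally uniform convergence of their signed distance functions. They form a compact metric space, because they are parametrized continuously by a boundary point in $\overline D$, a unit normal and a radius in $[a,\infty]$. The radius is continuous on this space.

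Pass to a subsequence along which the closures of the two classes of balls converge, in the Hausdorff metric, to compact families $\mathcal F_1,\mathcal F_2$ of discs. Their unions $E_1,E_2$ are closed. They have the following properties.

1. No point of $D$ is interior to a disc of one family and contained in a disc of the other. Otherwise the approximating balls would overlap inside $D$.
2. $|E_i\cap B_L|\ge v$ for $i=1,2$, and $D\subset E_1\cup E_2$. Indeed, a point outside $E_i$ is eventually outside all balls of class $i$. Fatou's lemma then gives the volume bounds, and shows that the open set $D\setminus(E_1\cup E_2)$ is null.
3. The families contain only finitely many small discs. This is because small balls that meet $D$ have their centers in $B_{4L}$, where the number of centers is uniformly bounded.
4. No segment of length $L^{1/3}$ in $B_{2L}$ has all its points at distance less than $a/2$ from both $E_1$ and $E_2$. Indeed, by regularity and compactness the segment contains a point $p$ such that $B(p,a/2)$ lies in a disc of one of the families. By property 1, this ball misses the other family.

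By property 1, two discs of different families that share a point of $D$ are externally tangent there. So at a point of $D\cap E_1\cap E_2$, the discs of one family that contain the point are nested and internally tangent.

We also use an elementary fact. A tangent segment of length $L^{1/3}$, starting on a sphere of radius at least $L/8$, stays within distance $4L^{-1/3}<a/2$ of that sphere.

**Step 2: the interface is spherical.** Since $B_L$ is connected, property 2 gives a point $x\in B_L\cap E_1\cap E_2$. If both families had a large disc containing $x$, a common tangent segment would violate property 4. So we may assume that no large disc of $\mathcal F_1$ contains $x$.

Let $H$ be the largest disc of $\mathcal F_1$ containing $x$, and let $\Sigma=\partial H$. Let $\Sigma_0$ be the set of points of $\Sigma\cap B_{2L}$ that lie in a large disc of $\mathcal F_2$. The large discs of each family form a compact family, so $\Sigma_0$ is relatively closed in $\Sigma\cap B_{2L}$.

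*Claim.* Suppose that $y\in\Sigma\cap B_{2L}\cap E_2$, and that $H$ is the largest disc of $\mathcal F_1$ containing $y$. Then a neighborhood of $y$ in $\Sigma$ lies in $\Sigma_0$.

The discs of $\mathcal F_1$ that miss $y$ are all the large ones and finitely many small ones, so their union is closed. Hence $E_1$ coincides with $H$ near $y$. By property 2, the points near $y$ outside $H$ lie in $E_2$. Since $E_2$ is closed, so does a neighborhood of $y$ in $\Sigma$.

Each disc of $\mathcal F_2$ meets this neighborhood in at most one point. By property 3, all but finitely many points of the neighborhood therefore lie in $\Sigma_0$. Since $\Sigma_0$ is relatively closed and $d\ge2$, all of them do. This proves the claim.

The claim applies to $x$, so $\Sigma_0$ contains $x$ and is infinite. It also applies to every $y\in\Sigma_0$. Indeed, a larger disc of $\mathcal F_1$ through $y$ would contain $\Sigma_0\setminus\{y\}$ in its interior, contrary to property 1. Thus $\Sigma_0$ is open and closed in $\Sigma\cap B_{2L}$. It therefore contains the connected set $\Sigma\cap B(x,L)$.

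**Step 3: contradiction.** We have $\Sigma_0\subset E_1\cap E_2$. If $H$ has radius at least $L/8$, then a tangent segment at $x$ violates property 4.

So $H$ has radius less than $L/8$, and then $\Sigma_0=\Sigma$. Let $p\in B_L\setminus H$, and let $y$ be the point of $\Sigma$ nearest to $p$. Then $p$ lies on the outward normal at $y$, and $0<|p-y|\le|p-x|<2L$. Hence $p$ is interior to a large disc of $\mathcal F_2$ tangent to $H$ at $y$. By property 1, $p\notin E_1$. Therefore $|E_1\cap B_L|\le|H|<v$, contrary to property 2. ∎

## 7. Proof of Theorem 1

### 7.1 Reduction to the lattice

In $\mathbb Z^d$, "connected" refers to nearest neighbors, and "$*$-connected" refers to neighbors in the $\ell^\infty$ norm.

Fix $L$ so large that Lemma 8 holds and that, for all $n\ge1$,
$$\mathbb P\big(\text{some $*$-connected set of $n$ vertices containing $0$ has at least $n/4$ irregular vertices}\big)\le e^{-n}.\tag{5}$$
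This is possible for the following reason. There are at most $C^n$ such sets, each with $2^n$ subsets. Vertices in the same residue class modulo 8 are regular independently. So a given set of at least $n/4$ vertices is entirely irregular with probability at most $\mathbb P(0\text{ is irregular})^{n/(4\cdot8^d)}$.

Fix $\delta$ from Lemma 8. From now on, the constants $c_i,C_i$ depend only on $d$, $L$ and $\delta$.

Call a vertex $z$ *heavy* if $|U\cap B(Lz,3L)|\ge\delta$. Call it *bad* if it is heavy or irregular, and *good* otherwise. Note that each site lies in at most $7^d$ of the balls $B(Lz,3L)$.

If $z,z'$ are adjacent good vertices, then $B(Lz,L)\cap B(Lz',L)$ contains a ball of radius $L/2$, which has volume $4^dv>4v$. Hence $O_z$ and $O_{z'}$ intersect. So an infinite good cluster produces an unbounded component of $O\subset\mathcal C$.

It therefore suffices to show that an infinite good cluster exists almost surely when $\alpha$ is close to 1. In that case the union of the unbounded components of $O$ is a stationary nonempty open set. It contains the origin with positive probability, which gives $\alpha_p(d)<1$.

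For $S\subset\mathbb Z^d$, let $\partial S$ be the set of vertices outside $S$ that are adjacent to $S$. We use a standard fact [DP, T]: *if $S$ is finite and connected and has connected complement, then $\partial S$ is $*$-connected.* To *fill* a finite connected set means to add the finite components of its complement. This can only shrink its boundary.

Suppose that all good clusters are finite. Take the box $[-M,M]^d$, add all good clusters that meet it or are adjacent to it, and fill the result. Call this finite set $S_M$. Then, for every $M$:
$$\partial S_M\text{ is $*$-connected, is entirely bad, and meets both halves of the first axis beyond distance }M.\tag{6}$$
We show that this has probability zero.

### 7.2 The plane

Corollary 7 is too weak for a union bound over all lattice paths. Instead we use the fact that every path is nearly straight at some scale, so that at this scale it lies mostly in one of a few tubes. The argument is in the spirit of Aizenman and Burchard [AB].

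**Lemma 9.** *Let $d=2$, and let $\alpha$ be sufficiently close to 1. The probability that some self-avoiding $*$-path of $n$ steps from $0$ is entirely bad decays exponentially in $n$.*

*Proof.* Let $K\ge2$ be an integer, to be chosen below, and put $J=8K^2$. It suffices to treat $n$ divisible by $K^J$.

Let $\gamma(0)=0,\gamma(1),\dots,\gamma(n)$ be a self-avoiding $*$-path. Put $u(i)=\gamma(i+1)-\gamma(i)$ for $0\le i<n$. Let $u_k$ be obtained by averaging $u$ over consecutive intervals of length $K^k$. The differences $u_k-u_{k+1}$ are orthogonal in $\ell^2$, and
$$\sum_{k=0}^{J-1}\|u_k-u_{k+1}\|_2^2\le\|u\|_2^2\le2n.$$
Choose $k<J$ with $\|u_k-u_{k+1}\|_2^2\le2n/J$. Put $s=K^k$ and $N=n/(Ks)$.

Divide time into $N$ intervals of length $Ks$. Call an interval *straight* if the sum of $|u_k-u_{k+1}|^2$ over it is at most $s/K$. The number of intervals that are not straight is at most $(2n/J)/(s/K)=N/4$.

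On a straight interval, the Cauchy–Schwarz inequality gives $\sum|u_k-u_{k+1}|\le s$. So at times divisible by $s$, the path is within distance $s$ of the linear interpolation between its positions at the ends of the interval. Both are $\sqrt2$-Lipschitz, so they are within distance $3s$ throughout the interval.

Let $y_j$ be a point of $s\mathbb Z^2$ nearest to $\gamma(jKs)$. For given $k$, there are at most $(2K+3)^{2N}$ possible sequences $(y_0,\dots,y_N)$. For each sequence, let $A$ be the union of the $7sL$-neighborhoods of the segments $[Ly_j,Ly_{j+1}]$. Then
$$|A|\le C_1NKs^2=C_1sn.$$
Moreover $B(L\gamma(i),3L)\subset A$ whenever $i$ lies in a straight interval.

Suppose that $\gamma$ is entirely bad and the event in (5) does not occur. Then at least $n/2$ of the times $i<n$ lie in straight intervals and have $\gamma(i)$ heavy. These vertices are distinct, so $|U\cap A|\ge c_1n$ with $c_1=\delta/98$.

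Assume that $1-\alpha\le c_1/(2C_1K^J)$. For each fixed $k$ and sequence $(y_j)$, Corollary 7 gives
$$\mathbb P(|U\cap A|\ge c_1n)\le\exp\Big(-\frac{c_1^2n}{8C_1s}\Big)=e^{-c_2KN},\qquad c_2=\frac{c_1^2}{8C_1}.$$
Since $c_2$ does not depend on $K$, we can choose $K$ with $(2K+3)^2e^{-c_2K}\le e^{-1}$. Now sum over the sequences and over $k$, using $N\ge n/K^J$. The probability in question is at most $e^{-n}+Je^{-n/K^J}$. ∎

If (6) holds for every $M$, then for infinitely many $j$ there is a bad self-avoiding $*$-path of $j$ steps starting at $(j,0)$. By Lemma 9 and the Borel–Cantelli lemma, this has probability zero. So an infinite good cluster exists almost surely.

Lemma 9 also shows that all bad $*$-clusters are finite. By planar duality, every box is surrounded by a circuit of good vertices. Joining points of the consecutive intersections $O_z\cap O_{z'}$ inside the sets $O_z$ gives a closed curve in $O$. This curve follows the rescaled circuit within distance $4L$, so it winds around the rescaled box with a margin $4L$ removed. Hence every component of $\mathbb R^2\setminus\mathcal C$ is bounded.

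### 7.3 Dimensions $d\ge3$

Here one coarse scale $s$ suffices, because a separating surface needs volume of order $s^{d-1}$, while the fluctuations have order $s^{d/2}$.

For a large integer $s$, put $\Lambda_y=sy+\{0,\dots,s-1\}^d$. Let $\Lambda_y^+$ be the union of the blocks $\Lambda_{y'}$ with $\|y'-y\|_\infty\le2$.

By the isoperimetric inequality in a box, there is $c_0>0$ with the following property. If $y,y'$ are adjacent and $S$ occupies between $1/4$ and $3/4$ of $\Lambda_y\cup\Lambda_{y'}$, then this box contains at least $2c_0s^{d-1}$ vertices of $\partial S$.

We define two kinds of exceptional index.

- $y$ is *defective* if $\Lambda_y^+$ contains a $*$-connected set of at least $s$ vertices, at least a quarter of which are irregular.
- $y$ is *loaded* if $\Lambda_y^+$ contains at least $c_0s^{d-1}$ heavy vertices.

**Separation forces exceptional indices.** Suppose that all good clusters are finite, and let $S=S_{ms}$ with $m\ge3$. Take the component of $0$ in $\{y:\#(\Lambda_y\cap S)\ge s^d/2\}$, fill it, and let $\Gamma$ be its boundary. Then $\Gamma$ is $*$-connected and meets both halves of the first axis. Writing $n=\#\Gamma$, it contains a vertex $(j,0,\dots,0)$ with $m\le j\le n$.

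We claim that every $y\in\Gamma$ is defective or loaded. Less than half of $\Lambda_y$ lies in $S$, while at least half of some adjacent block $\Lambda_{y'}$ does. So $\Lambda_y\cup\Lambda_{y'}$ contains at least $2c_0s^{d-1}$ vertices of $\partial S$.

By (6), $\partial S$ is $*$-connected and is too large in diameter to fit in $\Lambda_y^+$. So every $*$-component of $\partial S\cap\Lambda_y^+$ that meets $\Lambda_y\cup\Lambda_{y'}$ has at least $s$ vertices, all of them bad. If $y$ is not defective, at least three quarters of each such component is heavy. Then $y$ is loaded, which proves the claim.

**Exceptional indices are unlikely.** By (5), an index is defective with probability at most
$$p_s=(5s)^d\sum_{n\ge s}e^{-n},$$
which tends to 0 as $s\to\infty$. For $s\ge8$, indices in the same residue class modulo 6 are defective independently. So for large $s$, any $k$ given indices are all defective with probability at most $p_s^{k/6^d}$.

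For $k$ given indices $y$, let $A$ be the union of the balls $B(Lz,3L)$ over all $z$ in their blocks $\Lambda_y^+$. Then $|A|\le C_3ks^d$. If all these indices are loaded, then $|U\cap A|\ge c_3ks^{d-1}$, where $c_3=c_0\delta/35^d$. If $1-\alpha\le c_3/(2C_3s)$, Corollary 7 bounds the probability of this by
$$\exp(-c_4ks^{d-2}),\qquad c_4=c_3^2/(8C_3).$$

**Conclusion.** There are at most $nC^n$ possible sets $\Gamma$ of size $n$. At least half of the indices in $\Gamma$ are defective, or at least half are loaded. So for every $m\ge3$,
$$\mathbb P(\text{all good clusters are finite})\le\sum_{n\ge m}n(2C)^n\Big(p_s^{\,n/(2\cdot6^d)}+e^{-c_4s^{d-2}n/2}\Big).$$
Since $d\ge3$, we can fix $s$ so large that the series converges. Letting $m\to\infty$ shows that the probability is zero whenever $1-\alpha\le c_3/(2C_3s)$. This completes the proof of Theorem 1. ∎
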